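\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{convention}[thm]{}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calD}{\mathcal D}
\newcommand{\calN}{\mathcal N}
\newcommand{\calU}{\mathcal U}
\newcommand{\frS}{\mathfrak S}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\BTop}{\mathrm{BTop}}
\newcommand{\BSTop}{\mathrm{BSTop}}
\newcommand{\BO}{\mathrm{BO}}
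\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\BSp}{\mathrm{BSp}}

\begin{document}

\title{Topological Manifolds as Finite Quotients of Smooth Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the smoothing of topological manifolds by finite branched covers. We prove that every closed topological manifold, triangulable or not, is the quotient of a closed smooth manifold by a locally linear action of a finite group whose order is bounded in terms of the dimension. In dimension at least five, the smooth manifold is a space of ordered roots of one monic polynomial with continuous coefficients. The polynomial comes from a general result: a fibration with rationally acyclic fibers over a finite complex has a section over the zero set of such a polynomial. We also give consequences for tangent bundles and for torsion cohomology classes.
\end{abstract}

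\maketitle

\section{Introduction}\label{Sec: Intro}

The subject of this paper is the behavior of non-smoothable manifolds under finite branched covers. Kervaire \cite{Ker} found the first closed topological manifold with no smooth structure. Kirby and Siebenmann \cite{KS} found manifolds with no piecewise linear structure, and by the work of Manolescu \cite{Man} there are closed manifolds of every dimension $n\ge 5$ that are not homeomorphic to any simplicial complex. Ordinary finite covers do not remove the obstructions to smoothing, since Kervaire's example is already simply connected.

On the other hand, all of these obstructions are torsion classes. In algebraic geometry one disposes of torsion by allowing ramification (e.g.\ \cite{BG}, \cite{Bha}). This leads to the following problem. \emph{Does every closed topological manifold have a finite branched cover that is a smooth manifold? Can the cover be taken regular, so that the given manifold is the orbit space of a finite group acting on a smooth one?} The difficulty is that a branched cover has much more cohomology than its base, so removing one obstruction makes room for new ones. Moreover, the regular closure of a tower of branched covers by manifolds is in general not a manifold.

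Our covers are defined by a single equation. A \textbf{Weierstrass polynomial} of degree $d\ge1$ on a space $X$ is a family of monic polynomials
\[
P_x(w)=w^d+a_1(x)w^{d-1}+\dots+a_d(x)
\]
with continuous coefficients $a_i\colon X\to\bbC$. Multiple roots are allowed. The \textbf{zero set} and the \textbf{splitting space} of $P$ are
\begin{align*}
Z_P&:=\{(x,z)\in X\times\bbC : P_x(z)=0\},\\
M_P&:=\{(x,z_1,\dots,z_d)\in X\times\bbC^d : P_x(w)=(w-z_1)\cdots(w-z_d)\}.
\end{align*}
The symmetric group $\frS_d$ acts on $M_P$ with orbit space $X$. Our main theorem answers both questions affirmatively.

\begin{theoremalpha}\label{Thm: A}
Let $X$ be a closed connected topological manifold of dimension $n$.
\begin{enumerate}[(i)]
\item There are a closed connected smooth manifold $M$ and a finite group $G$, acting effectively and locally linearly on $M$ by homeomorphisms, such that
\[
X\cong M/G.
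\]
The order of $G$ is bounded by a constant depending only on $n$.
\item If $n\ge5$, there is a Weierstrass polynomial $P$ on $X$, whose degree $d$ depends only on $n$, such that $M_P$ is a closed smoothable manifold. Near a point at which the distinct roots have multiplicities $m_1,\dots,m_r$, the action of the stabilizer $\prod_i\frS_{m_i}$ is topologically conjugate to its linear action on
\[
\bbR^{\,n-2(d-r)}\oplus V_{m_1}\oplus\dots\oplus V_{m_r},\qquad V_m:=\{z\in\bbC^m: z_1+\dots+z_m=0\}.
\]
Here the action on the first summand is trivial.
\end{enumerate}
\end{theoremalpha}

One cannot ask for the action to be smooth, because the orbit space of a smooth action of a finite group is triangulable \cite{Ill}. The degree $d$ in (ii) cannot be chosen independently of $n$ for the covers we construct (\S\ref{Subsec: Degree}).

The polynomials we construct are \emph{transverse} in the sense of Definition~\ref{Def: Transverse}. For a transverse polynomial, the stable tangent bundle of $M_P$ is the pullback of that of $X$. Thus the rational Pontryagin classes of $X$ survive on $M_P$. The next theorem shows that they are the only obstruction to making the stable tangent bundle trivial.

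\begin{theoremalpha}\label{Thm: B}
Let $X$ be a closed oriented topological manifold of dimension $n\ge5$.
\begin{enumerate}[(i)]
\item There is a transverse Weierstrass polynomial $P$ on $X$, of degree depending only on $n$, such that $M_P$ has a smooth structure whose stable tangent bundle underlies a quaternionic vector bundle. In particular, $M_P$ is spin and stably complex.
\item There is a transverse Weierstrass polynomial $P$ on $X$ such that $M_P$ has a stably parallelizable smooth structure if and only if the rational Pontryagin classes of $X$ vanish.
\end{enumerate}
\end{theoremalpha}

Theorems~\ref{Thm: A} and~\ref{Thm: B} are proved in \S\ref{Sec: Lifting}. They rest on the following statement, in which manifolds play no role.

\begin{theoremalpha}\label{Thm: C}
Let $K$ be a finite CW complex, and let $E\to K$ be a Hurewicz fibration whose fibers are rationally acyclic and have the homotopy type of CW complexes. Then there are a Weierstrass polynomial $P$ on $K$ and a continuous map $s\colon Z_P\to E$ over $K$.
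\end{theoremalpha}

Here is an outline of the argument. We build the pair $(P,s)$ one skeleton at a time. Over a cell with fiber $F$, such a pair is a map to the space $\calD_d(F)$ of effective divisors of degree $d$ in a disc whose points are labelled by $F$, where points may collide only if their labels agree. We show that $\calD_d(F)$ is rationally acyclic (Proposition~\ref{Prop: Acyclic}). Divisors can be placed side by side, and this operation forces the limit of the spaces $\calD_d(F)$ to be a simple space. Its homotopy groups are therefore torsion. It follows that the obstruction to extending $(P,s)$ over a cell vanishes once $(P,s)$ is replaced by sufficiently many parallel copies of itself (Proposition~\ref{Prop: Multiple}). The result is again a single polynomial, so towers of covers never arise.

To deduce Theorem~\ref{Thm: A}, we apply this to the fibration $\BO\to\BTop$, whose fiber has finite homotopy groups. It remains to perturb $P$ so that $M_P$ is a manifold. For this we approximate the coefficients by functions that are smooth in some chart about each point (Lemma~\ref{Lemma: LocSmooth}). These charts need not be smoothly compatible, but Sard's theorem can be applied in each of them.

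Several matters are left open. The proof gives no explicit upper bound for $d$. We treat only closed manifolds, and we do not know whether $G$ can be chosen abelian or solvable.

There are other ways to pass from a manifold to a smooth one. By Thom \cite{Tho}, every closed oriented topological manifold receives a map of non-zero degree from a smooth manifold; see \cite{Gai} for an explicit construction. Akbulut and Taylor \cite{AT} resolve piecewise linear manifolds by topological blow-ups. Neither method produces a finite map. For closed hyperbolic manifolds, Sullivan \cite{Sul}, building on \cite{DS}, proved that some unbranched finite cover is stably parallelizable. Theorem~\ref{Thm: B}(ii) is a branched version of this for arbitrary manifolds. We are not aware of an earlier proof of Theorem~\ref{Thm: A}, even without the requirement that the cover be regular.

Several ingredients of the proof are borrowed. Weierstrass polynomials \emph{without} multiple roots were studied by Gorin--Lin \cite{GL} and Hansen \cite{Han}. Splitting spaces are topological versions of the cameral covers of \cite{Don}. Labelled configurations and their juxtaposition by little discs come from the work of May \cite{May} and Segal \cite{Seg1}, and the collision rule for $\calD_d(F)$ is modelled on Segal's spaces of disjoint divisors \cite{Seg2}. Removing torsion obstructions skeleton by skeleton by passing to multiples is a familiar device, used for instance by L\"uck and Oliver \cite{LO}.

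The plan of the paper is the following. In \S\ref{Sec: Prelim} we state the results that we quote. The spaces $\calD_d(F)$ are introduced in \S\ref{Sec: Divisors}, and Theorem~\ref{Thm: C} is proved in \S\ref{Sec: Stab}. In \S\ref{Sec: Local} we show that transverse polynomials are dense and describe the local structure of their splitting spaces. These results are combined in \S\ref{Sec: Lifting}, and \S\ref{Sec: Examples} contains examples.

\subsection*{Conventions}

\begin{convention}
A \textbf{manifold} is a second countable Hausdorff topological manifold without boundary. A \textbf{chart} is a homeomorphism from an open subset onto an open subset of $\bbR^n$.
\end{convention}

\begin{convention}
A continuous map $f=(f_1,\dots,f_k)\colon X\to\bbR^k$ on a manifold is a \textbf{submersion at} $x$ if $f_1,\dots,f_k$ are the first $k$ coordinates of a chart about $x$. This condition is open in $x$, and it passes to subsets of the functions $f_i$.
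\end{convention}

\begin{convention}
Homology is singular homology. A space is \textbf{rationally acyclic} if it has the rational homology of a point. Such a space is non-empty and path connected. A path connected space is \textbf{simple} if $\pi_1$ acts trivially on $\pi_j$ for all $j\ge1$.
\end{convention}

\begin{convention}
$\bbD\subset\bbC$ is the open unit disc, and $\Sym^d(Y):=Y^d/\frS_d$. Taking roots is a homeomorphism from the space of monic polynomials of degree $d$ onto $\Sym^d(\bbC)$.
\end{convention}

\section{Preliminaries on topological manifolds and homotopy theory}\label{Sec: Prelim}

We record here the known results used in the proofs, in the form in which they will be needed.

\subsection{Transversality}

\begin{fact}[Siebenmann]\label{Fact: Product}
Let $X$ be a manifold, and let $f\colon X\to\bbR^k$ be a submersion at every point of a compact set $C\subset f^{-1}(0)$. Then there are an open neighborhood $L$ of $C$ in $f^{-1}(0)$, which is a manifold, an open ball $N$ about $0\in\bbR^k$, and an open embedding $j\colon L\times N\to X$ with $j(x,0)=x$ and $f(j(x,t))=t$.
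\end{fact}

\begin{proof}
This is the union lemma for product charts of a submersion; see \cite[\S6]{Sie} and \cite[Essay~II, \S1]{KS}.
\end{proof}

\begin{fact}[Kirby--Siebenmann, Quinn]\label{Fact: Transv}
Let $X$ be a closed manifold, $B\subset X$ a closed subset, and $f\colon X\to\bbR^k$ a continuous map that is a submersion at every point of $B\cap f^{-1}(0)$. Then $f$ is a uniform limit of continuous maps $f'$ such that $f'=f$ near $B$ and $f'$ is a submersion at every point of $f'^{-1}(0)$.
\end{fact}

\begin{proof}
By Fact~\ref{Fact: Product}, the map $f$ is transverse to $0$ near $B$ in the microbundle sense. Now apply the relative transversality theorem for maps \cite[Essay~III, Thm.~1.1]{KS}. The dimensions excluded there are covered by Quinn \cite{Qui}; see also \cite[\S9.5]{FQ}.
\end{proof}

\subsection{Smoothing theory}

We write $\tau_X\colon X\to\BTop$ for the map classifying the stable tangent microbundle of a manifold $X$. An orientation lifts it to the universal cover $\BSTop$.

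\begin{fact}[Kirby--Siebenmann, Kervaire--Milnor]\label{Fact: Smoothing}\
\begin{enumerate}[(i)]
\item The homotopy fiber $\Top/\mathrm O$ of $\BO\to\BTop$ is simply connected and has finite homotopy groups.
\item If $\dim X\ge5$ and $\xi\colon X\to\BO$ lifts $\tau_X$ up to homotopy, then $X$ has a smooth structure whose stable tangent bundle is classified by $\xi$.
\item $\BTop$ and $\BSTop$ are homotopy equivalent to CW complexes with finite skeleta.
\end{enumerate}
\end{fact}

\begin{proof}
For (i) and (ii) see \cite[Essays IV and V]{KS}; the finiteness in (i) uses \cite{KM}. By (i), the simply connected space $\BSTop$ has finitely generated homotopy groups, so it has a model with finite skeleta. The same then holds for $\BTop\simeq\BSTop\times\mathbb{RP}^\infty$.
\end{proof}

\begin{fact}[{Freedman--Quinn \cite[\S8.6]{FQ}}]\label{Fact: Four}
A closed connected $4$-manifold whose Kirby--Siebenmann invariant in $\bbZ/2$ vanishes becomes smoothable after connected sum with sufficiently many copies of $S^2\times S^2$.
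\end{fact}

Recall also that the Kirby--Siebenmann invariant is additive under connected sum, and that manifolds of dimension at most $3$ are smoothable.

\subsection{Homotopy theory}

\begin{fact}[{Serre \cite{Ser}; see \cite[Ch.~II]{HMR}}]\label{Fact: Serre}
A simple space is rationally acyclic if and only if all of its homotopy groups are torsion groups.
\end{fact}

\begin{fact}\label{Fact: ANR}
Let $Y$ have the homotopy type of a CW complex, and let $Z$ be a compact subset of a metrizable space. Every map $Z\to Y$ is homotopic to one that extends to a neighborhood of $Z$. Two maps from a neighborhood of $Z$ to $Y$ that are homotopic on $Z$ are homotopic on a smaller neighborhood.
\end{fact}

\begin{proof}
The space $Y$ is homotopy equivalent to an absolute neighborhood retract for metrizable spaces \cite{Mil}. Maps to such a space extend from closed subsets to neighborhoods \cite{Hu}. Apply this to maps and then to homotopies.
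\end{proof}

The homotopy fiber of a map between spaces of CW homotopy type again has CW homotopy type \cite{Mil}. We use this without further comment.

\section{Spaces of labelled divisors}\label{Sec: Divisors}

In this section we define the spaces that classify a Weierstrass polynomial together with a map on its zero set. The goal is Proposition~\ref{Prop: Acyclic}, which computes their rational homology.

\begin{defi}
Let $F$ be a space and $d\ge1$. The space of \textbf{labelled divisors} is the subspace
\[
\calD_d(F):=\Bigl\{\textstyle\sum_{i=1}^d(z_i,f_i) \;:\; f_i=f_j\text{ whenever }z_i=z_j\Bigr\}\subset\Sym^d(\bbD\times F).
\]
We write $q\colon\calD_d(F)\to\Sym^d(\bbD)$ for the map that forgets the labels.
\end{defi}

Thus a point of $\calD_d(F)$ is an effective divisor of degree $d$ on $\bbD$ with a map from its support to $F$. Quotient maps by finite groups are open, so they remain quotient maps after taking products and after restricting to invariant subspaces. This gives the continuity of all the operations on labelled divisors that appear below.

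If $U\subset F$ is open, then $\calD_d(U)$ is open in $\calD_d(F)$. A map $F\to F'$ induces a map $\calD_d(F)\to\calD_d(F')$ over $\Sym^d(\bbD)$, and a homotopy induces a homotopy over $\Sym^d(\bbD)$.

\begin{lemma}\label{Lemma: Classify}
Let $S$ be a compact Hausdorff space. Continuous maps $\varphi\colon S\to\calD_d(F)$ correspond bijectively to pairs $(P,\lambda)$, where $P$ is a Weierstrass polynomial of degree $d$ on $S$ with all roots in $\bbD$ and $\lambda\colon Z_P\to F$ is continuous.
\end{lemma}

\begin{proof}
Only continuity is at issue. Suppose that $(P,\lambda)$ is given. The projection $M_P\to S$ is a continuous surjection of compact Hausdorff spaces, hence a quotient map. Its composite with $\varphi$ is the continuous map $(x,z_1,\dots,z_d)\mapsto\sum_i(z_i,\lambda(x,z_i))$. So $\varphi$ is continuous.

Conversely, suppose that $\varphi$ is continuous. Then $q\circ\varphi$ defines $P$. Let $(x,z)\in Z_P$, and let $U$ be an open neighborhood of $\lambda(x,z)$. Choose disjoint open discs $B_1,\dots,B_r$ about the distinct roots of $P_x$, with $z\in B_1$. The labelled divisors supported in
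\[
(B_1\times U)\cup(B_2\times F)\cup\dots\cup(B_r\times F)
\]
form an open neighborhood of $\varphi(x)$. Hence $\lambda(x',z')\in U$ for all $(x',z')\in Z_P$ with $x'$ near $x$ and $z'\in B_1$.
\end{proof}

We will use the following standard comparison principle.

\begin{lemma}\label{Lemma: MV}
Let $f\colon A\to A'$ be continuous, and let $\{A_i\}$ and $\{A_i'\}$ be open covers with the same index set and with $f(A_i)\subset A'_i$. Suppose that $\bigcap_{i\in I}A_i\to\bigcap_{i\in I}A'_i$ is a rational homology isomorphism for every finite non-empty $I$. Then so is $f$.
\end{lemma}

\begin{proof}
For finite covers, use the Mayer--Vietoris sequence and induction on the number of sets. The general case follows by passing to the direct limit.
\end{proof}

\begin{prop}\label{Prop: Acyclic}
If $F$ is a rationally acyclic simplicial complex, then $\calD_d(F)$ is rationally acyclic for every $d\ge1$.
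\end{prop}

\begin{proof}
All homology in this proof is rational. Put $S:=\Sym^d(\bbD)$ and $\calD:=\calD_d(F)$. Let $S^\circ\subset S$ be the open set of divisors with at least two distinct points, and put $\calD^\circ:=q^{-1}(S^\circ)$. Since $S$ is contractible, the five lemma reduces the proposition to the bijectivity of the two maps
\begin{equation}\label{Eqn: TwoMaps}
q_*\colon H_*(\calD^\circ)\to H_*(S^\circ)\qquad\text{and}\qquad q_*\colon H_*(\calD,\calD^\circ)\to H_*(S,S^\circ).
\end{equation}
We argue by induction on $d$.

Consider the first map. For $d=1$ both spaces are empty. In general, let $r\ge2$, let $B_1,\dots,B_r$ be disjoint non-empty convex open subsets of $\bbD$, and let $m_1,\dots,m_r$ be positive integers with sum $d$. Call the set $W$ of divisors having degree $m_i$ in each $B_i$ a \emph{box}. The boxes form an open cover of $S^\circ$. Choosing homeomorphisms $B_i\cong\bbD$, we get
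\[
W\cong\prod_i\Sym^{m_i}(\bbD),\qquad q^{-1}(W)\cong\prod_i\calD_{m_i}(F).
\]
Each $m_i$ is less than $d$, so both spaces are rationally acyclic. The intersection of two boxes, given by sets $B_i$ and $B'_j$, is a finite disjoint union of boxes: sort its divisors by their degrees in the convex sets $B_i\cap B'_j$. The same is then true of any finite intersection of boxes. By Lemma~\ref{Lemma: MV}, the first map in \eqref{Eqn: TwoMaps} is bijective.

For the second map, let $U_v\subset F$ be the open star of the vertex $v$, and put
\[
\calN:=\bigcup_v\calD_d(U_v),\qquad\calN^\circ:=\calN\cap\calD^\circ.
\]
A labelled divisor outside $\calD^\circ$ has only one label, so it lies in $\calN$. Thus $\calD$ is the union of the open sets $\calN$ and $\calD^\circ$, and excision gives $H_*(\calN,\calN^\circ)\cong H_*(\calD,\calD^\circ)$.

Let $c\colon F\times S\to\calN$ send $(f,D)$ to the divisor $D$ with constant label $f$. A finite intersection $U$ of open stars is empty or contractible, and the corresponding intersection of the sets $\calD_d(U_v)$ is $\calD_d(U)$. If $U$ is contractible, then $U\times S$ and $\calD_d(U)$ are both homotopy equivalent to $S$ over $S$. Hence $c\colon U\times S\to\calD_d(U)$ is a homology isomorphism, and so is its restriction over $S^\circ$. Applying Lemma~\ref{Lemma: MV} over $S$ and over $S^\circ$, we obtain an isomorphism
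\[
c_*\colon H_*(F\times S,F\times S^\circ)\to H_*(\calN,\calN^\circ).
\]
Finally, $q\circ c$ is the projection to $S$. It induces an isomorphism on the homology of these pairs because $F$ is rationally acyclic. So the second map in \eqref{Eqn: TwoMaps} is bijective.
\end{proof}

\section{Stabilization argument}\label{Sec: Stab}

We now pass from homology to homotopy and prove Theorem~\ref{Thm: C}. Until the proof of that theorem, $F$ is a fixed rationally acyclic simplicial complex with a base point $f_0$, and $\calD_d:=\calD_d(F)$. By Proposition~\ref{Prop: Acyclic}, each $\calD_d$ is path connected.

The subspace $A_d:=\calD_d(\{f_0\})\cong\Sym^d(\bbD)$ is contractible, and we use it in place of a base point. The groups $\pi_j(\calD_d,a)$ for $a\in A_d$ are canonically identified by paths in $A_d$, compatibly with the action of $\pi_1$. We denote them by $\pi_j(\calD_d)$. A map of pairs $(\calD_d,A_d)\to(\calD_{d'},A_{d'})$ induces homomorphisms of these groups, and they depend only on its homotopy class as a map of pairs.

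\begin{defi}
A \textbf{little disc} is a map $e\colon\bbD\to\bbD$ of the form $e(z)=c+\rho z$ with $\rho>0$. It acts on labelled divisors by moving the points and keeping their labels.
\begin{enumerate}[(i)]
\item Given little discs $e_1,\dots,e_m$ with disjoint images, the associated \textbf{juxtaposition} is
\[
\mu\colon(\calD_d)^m\to\calD_{md},\qquad(x_1,\dots,x_m)\mapsto e_{1*}x_1+\dots+e_{m*}x_m.
\]
\item For $d\le d'$, a \textbf{stabilization} is a map $\calD_d\to\calD_{d'}$ of the form $x\mapsto e_*x+b$. Here $e$ is a little disc, and $b$ is an effective divisor of degree $d'-d$ on $\bbD\setminus e(\bbD)$ with all labels equal to $f_0$.
\end{enumerate}
\end{defi}

The space of pairs $(e,b)$ in (ii) is path connected. Indeed, the space of pairs consisting of a point $c\in\bbD$ and a divisor of degree $d'-d$ avoiding $c$ is path connected, and along any path in it one can take the radius $\rho$ uniformly small. Hence any two stabilizations are homotopic as maps of pairs, and they induce the same homomorphism
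\[
\sigma_{d,d'}\colon\pi_j(\calD_d)\to\pi_j(\calD_{d'}).
\]
A composite of stabilizations is a stabilization, so these homomorphisms form a direct system. If all but one of the arguments of $\mu$ are fixed in $A_d$, the resulting map is a stabilization. Therefore
\begin{equation}\label{Eqn: Sum}
\mu_*(\alpha_1,\dots,\alpha_m)=\sigma_{d,md}(\alpha_1)+\dots+\sigma_{d,md}(\alpha_m)
\end{equation}
for $\alpha_1,\dots,\alpha_m\in\pi_j(\calD_d)$ and $j\ge1$. We use additive notation even when $j=1$.

\begin{lemma}\label{Lemma: Torsion}
For every $j\ge1$, the group $\varinjlim_d\pi_j(\calD_d)$ is a torsion group.
\end{lemma}

\begin{proof}
Let $\calD_\infty$ be the mapping telescope of a sequence of stabilizations $\calD_1\to\calD_2\to\cdots$. Its homotopy and homology groups are the direct limits of those of the $\calD_d$. In particular it is rationally acyclic, by Proposition~\ref{Prop: Acyclic}. By Fact~\ref{Fact: Serre}, it suffices to show that it is simple.

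Let $\gamma\in\pi_1(\calD_d)$ and $\alpha\in\pi_j(\calD_d)$. In the product $\calD_d\times\calD_d$, the class $(\gamma,0)$ acts trivially on $(0,\alpha)$. Applying a juxtaposition and using \eqref{Eqn: Sum}, we see that $\sigma_{d,2d}(\gamma)$ acts trivially on $\sigma_{d,2d}(\alpha)$. Any two classes in the direct limits come from a common $\calD_d$, so $\calD_\infty$ is simple.
\end{proof}

\begin{prop}\label{Prop: Multiple}
Let $j\ge0$, and let $\varphi\colon S^j\to\calD_d$ be continuous. There is $m_0\ge1$ with the following property. For every positive multiple $m$ of $m_0$ and every $m$-fold juxtaposition $\mu$, the map
\[
\mu\circ(\varphi,\dots,\varphi)\colon S^j\to\calD_{md}
\]
extends to the ball $D^{j+1}$.
\end{prop}

\begin{proof}
For $j=0$ this holds because $\calD_{md}$ is path connected. Let $j\ge1$. After a free homotopy, $\varphi$ sends the base point into $A_d$ and defines a class $\alpha\in\pi_j(\calD_d)$. By Lemma~\ref{Lemma: Torsion}, there are $d'\ge d$ and $m_1\ge1$ with $m_1\sigma_{d,d'}(\alpha)=0$. Let $m_0$ be a multiple of $m_1$ with $m_0d\ge d'$. By \eqref{Eqn: Sum}, the class of the map in question is
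\[
m\,\sigma_{d,md}(\alpha)=\sigma_{d',md}\bigl(m\,\sigma_{d,d'}(\alpha)\bigr)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: C}]
We construct $(P,s)$ over the skeleta $K^k$ by induction on $k$, keeping all roots in $\bbD$. Over $K^0$, take $P_x(w)=w$ and choose a point in each fiber. Suppose that $(P,s)$ has been constructed over $K^{k-1}$, with $P$ of degree $d$.

Let $\chi\colon D^k\to K$ be the characteristic map of a $k$-cell. Since $D^k$ is contractible, there are a rationally acyclic simplicial complex $F_\chi$ and mutually inverse fiber homotopy equivalences
\[
g_\chi\colon\chi^*E\to D^k\times F_\chi,\qquad h_\chi\colon D^k\times F_\chi\to\chi^*E.
\]
Pull $(P,s)$ back to $S^{k-1}$, and compose the section with $g_\chi$ and the projection to $F_\chi$. By Lemma~\ref{Lemma: Classify}, this gives a map $\varphi_\chi\colon S^{k-1}\to\calD_d(F_\chi)$.

There are finitely many $k$-cells, so one integer $m$ satisfies the conclusion of Proposition~\ref{Prop: Multiple} for all the maps $\varphi_\chi$. Fix little discs $e_1,\dots,e_m$ with disjoint images. Let $P'$ be the polynomial of degree $md$ on $K^{k-1}$ whose roots are the points $e_i(z)$, where $z$ runs over the roots of $P$ with multiplicity and $1\le i\le m$. Then $Z_{P'}$ is the disjoint union of $m$ copies of $Z_P$, and we put $s'(x,e_i(z)):=s(x,z)$. For the pair $(P',s')$, the map attached to the cell $\chi$ is $\mu\circ(\varphi_\chi,\dots,\varphi_\chi)$. It therefore extends to $D^k$, and we may take the extension to be constant along radii near the boundary.

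By Lemma~\ref{Lemma: Classify}, the extension is a Weierstrass polynomial $Q_\chi$ on $D^k$ extending $\chi^*P'$, together with a map $\lambda_\chi\colon Z_{Q_\chi}\to F_\chi$. Define a map over $D^k$ by
\[
s_\chi\colon Z_{Q_\chi}\to\chi^*E,\qquad s_\chi(y,z):=h_\chi\bigl(y,\lambda_\chi(y,z)\bigr).
\]
Let $Z_\partial$ be the part of $Z_{Q_\chi}$ over $S^{k-1}$. On $Z_\partial$ the map $s_\chi$ equals $h_\chi\circ g_\chi\circ\chi^*s'$, which is homotopic to $\chi^*s'$ over $S^{k-1}$. By our choice of extension, $Z_\partial$ has a collar in $Z_{Q_\chi}$, so its inclusion is a closed cofibration. Since $\chi^*E\to D^k$ is a Hurewicz fibration, the homotopy extends to a homotopy of $s_\chi$ over $D^k$. We may thus assume that $s_\chi=\chi^*s'$ on $Z_\partial$.

The polynomials $P'$ and $Q_\chi$ glue to a Weierstrass polynomial $P''$ on $K^k$. The map
\[
Z_{P'}\sqcup\bigsqcup_\chi Z_{Q_\chi}\to Z_{P''}
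\]
is a continuous surjection of compact Hausdorff spaces, hence a quotient map. So $s'$ and the $s_\chi$ glue to a continuous map $Z_{P''}\to E$ over $K^k$. This completes the induction.
\end{proof}

\section{The local structure of splitting spaces}\label{Sec: Local}

The splitting space of the polynomial given by Theorem~\ref{Thm: C} may be very singular. We show here that, on a manifold, a small perturbation makes it a manifold. Let $v\colon\bbC^d\to\bbC^d$ send $(z_1,\dots,z_d)$ to the vector of non-leading coefficients of $\prod_i(w-z_i)$. If $P$ has coefficient map $a\colon X\to\bbC^d$, then $M_P$ is the zero set of
\[
\Phi_P\colon X\times\bbC^d\to\bbC^d,\qquad\Phi_P(x,z):=v(z)-a(x).
\]

\begin{defi}\label{Def: Transverse}
A map from a manifold $X$ to a Euclidean space is \textbf{locally smoothable} if $X$ is covered by charts in each of which the map is $C^\infty$. No compatibility between these charts is required. A Weierstrass polynomial $P$ on $X$ is \textbf{transverse} if $X$ is covered by charts $W$ such that the coefficient map is $C^\infty$ on $W$ and $0$ is a regular value of $\Phi_P$ on $W\times\bbC^d$.
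\end{defi}

\begin{lemma}\label{Lemma: LocSmooth}
On a closed manifold $X$, every continuous map $f\colon X\to\bbR^N$ is a uniform limit of locally smoothable maps.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. Choose a finite open cover $U_1,\dots,U_r$ of $X$ and points $x_i\in U_i$ such that $|f-f(x_i)|<\varepsilon$ on $U_i$. Choose continuous functions $g_i\colon X\to\bbR$ such that $g_i=-1$ outside $U_i$ and the sets $\{g_i=1\}$ cover $X$. For a non-empty $I\subset\{1,\dots,r\}$, write $g_I:=(g_i)_{i\in I}$. We claim that, after changing each $g_i$ by less than $1/2$, the following holds for all $I$:
\begin{equation}\label{Eqn: Crossing}
g_I\text{ is a submersion at every point of }g_I^{-1}(0).
\end{equation}

Treat the subsets one at a time, in order of non-increasing cardinality. Suppose that \eqref{Eqn: Crossing} holds for all subsets preceding $I$, and put $B:=\bigcup_{j\notin I}g_j^{-1}(0)$. A point of $B\cap g_I^{-1}(0)$ lies in the zero set of $g_{I\cup\{j\}}$ for some $j\notin I$. That map is a submersion at the point, and hence so is $g_I$. By Fact~\ref{Fact: Transv}, an arbitrarily small change of $g_I$, trivial near $B$, achieves \eqref{Eqn: Crossing} for $I$. Any subset $J$ preceding $I$ contains an index outside $I$. So the zero set of $g_J$ lies in $B$ both before and after the change, and \eqref{Eqn: Crossing} remains true for $J$. This proves the claim.

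The set of points at which $g_I$ is not a submersion is compact and misses $g_I^{-1}(0)$. Hence there is $0<\delta<1/2$ such that, for every $I$, the map $g_I$ is a submersion wherever $|g_i|\le\delta$ for all $i\in I$. Let $\psi\colon\bbR\to[0,1]$ be a smooth function that vanishes on $(-\infty,-\delta]$ and equals $1$ on $[\delta,\infty)$. Put $t_i:=\psi\circ g_i$. Then $t_i$ vanishes outside $U_i$, and $\sum_it_i\ge1$ everywhere. Therefore
\[
f':=\frac{\sum_it_i\,f(x_i)}{\sum_it_i}
\]
is well defined and satisfies $|f'-f|<\varepsilon$.

Given $x\in X$, let $I:=\{i:|g_i(x)|\le\delta\}$. There is a chart about $x$ having the functions $g_i$, $i\in I$, among its coordinates. For $i\notin I$ the function $t_i$ is constant near $x$. After shrinking the chart, all the $t_i$ are smooth in it, and so is $f'$.
\end{proof}

\begin{cor}\label{Cor: Dense}
Let $P$ be a Weierstrass polynomial on a closed manifold $X$, and let $\calU\subset X\times\bbC$ be a neighborhood of $Z_P$. There is a transverse Weierstrass polynomial $P'$ of the same degree with $Z_{P'}\subset\calU$.
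\end{cor}

\begin{proof}
By compactness and the continuity of roots, $Z_{P'}\subset\calU$ whenever the coefficients of $P'$ are uniformly close enough to those of $P$. By Lemma~\ref{Lemma: LocSmooth}, the coefficient map of $P$ can be approximated by a map $a'$ that is smooth in each of finitely many charts $W$ covering $X$. By Sard's theorem, there are arbitrarily small $c\in\bbC^d$ that are regular values of $v(z)-a'(x)$ on every $W\times\bbC^d$. Let $P'$ have coefficient map $a'+c$.
\end{proof}

\begin{prop}\label{Prop: Local}
Let $P$ be a transverse Weierstrass polynomial of degree $d$ on a closed $n$-manifold $X$, and let $\pi\colon M_P\to X$ be the projection.
\begin{enumerate}[(i)]
\item $M_P$ is a closed $n$-manifold, and $\pi$ induces a homeomorphism $M_P/\frS_d\cong X$.
\item The action of $\frS_d$ has the local form described in Theorem~\ref{Thm: A}(ii). In particular, it is locally linear, and it is free on a dense open set.
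\item $\tau_{M_P}$ is homotopic to $\tau_X\circ\pi$.
\item If $X$ is oriented, then $M_P$ has an orientation for which $\pi$ has degree $d!$ over each component of $X$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W$ be a chart as in Definition~\ref{Def: Transverse}. Then $\pi^{-1}(W)$ is an $\frS_d$-invariant smooth submanifold of $W\times\bbC^d$ of dimension $n$. The space $M_P$ is compact because the roots are bounded, and $M_P/\frS_d\to X$ is a continuous bijection. This proves (i).

Let $y\in\pi^{-1}(W)$ be a point with root multiplicities $m_1,\dots,m_r$. Its stabilizer is $H=\prod_i\frS_{m_i}$. The differential of the invariant map $\Phi_P$ gives an exact sequence of real representations of $H$,
\[
0\longrightarrow T_y\pi^{-1}(W)\longrightarrow\bbR^n\oplus\bbC^d\longrightarrow\bbC^d\longrightarrow0.
\]
Here $H$ permutes the coordinates of the middle copy of $\bbC^d$ and acts trivially on the other two summands. So the tangent space is the sum of $\bigoplus_iV_{m_i}$ and a trivial representation, whose dimension must be $n-2(d-r)$. The slice theorem for the smooth action on $\pi^{-1}(W)$ now gives (ii).

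By the implicit function theorem, $\Phi_P$ is a submersion at every point of the compact set $M_P$. Fact~\ref{Fact: Product} then gives an open embedding $M_P\times\bbR^{2d}\to X\times\bbC^d$ extending the inclusion. Restricting tangent microbundles to $M_P$ proves (iii).

For (iv), orient $M_P$ as a fiber of $\Phi_P$. Where the roots are distinct, $v$ is a local biholomorphism, so $\pi$ is an orientation preserving local homeomorphism there. By (ii), every component of $X$ contains points over which the roots are distinct. Such a point has $d!$ preimages.
\end{proof}

\section{Lifting on branched covers}\label{Sec: Lifting}

The results of the last two sections combine to give the following theorem, from which Theorems~\ref{Thm: A} and~\ref{Thm: B} follow.

\begin{thm}\label{Thm: Lift}
Let $u\colon Y\to B$ be a map between connected spaces of CW homotopy type whose homotopy fiber is rationally acyclic. Let $K$ be a finite CW complex and $\beta\colon K\to B$ a map. There is an integer $d$ with the following property. For every closed manifold $X$ and every map $\kappa\colon X\to K$, there is a transverse Weierstrass polynomial $P$ of degree $d$ on $X$ such that
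\[
\beta\circ\kappa\circ\pi\colon M_P\to B
\]
lifts to $Y$ up to homotopy.
\end{thm}

\begin{proof}
Replace $u$ by a Hurewicz fibration and pull it back along $\beta$. Theorem~\ref{Thm: C} gives a Weierstrass polynomial $Q$ on $K$ such that $Z_Q\to K\to B$ lifts to $Y$. Let $d$ be its degree.

Given $\kappa$, consider the polynomial $\kappa^*Q$ on $X$. The composite $X\times\bbC\to X\to K\to B$ lifts to $Y$ on the compact set $Z_{\kappa^*Q}$. By Fact~\ref{Fact: ANR}, applied first to $Y$ and then to $B$, it lifts up to homotopy on a neighborhood $\calU$ of that set. Corollary~\ref{Cor: Dense} gives a transverse polynomial $P$ of degree $d$ with $Z_P\subset\calU$. The projection $\pi$ factors through $\calU$ by $(x,z_1,\dots,z_d)\mapsto(x,z_1)$, and this gives the required lift.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: A}]
Suppose first that $n\ge5$. By Facts~\ref{Fact: Smoothing}(i) and~\ref{Fact: Serre}, the map $u\colon\BO\to\BTop$ has rationally acyclic homotopy fiber. Let $K$ be the $n$-skeleton of a model of $\BTop$ with finite skeleta, and let $\beta$ be the inclusion. The integer $d$ of Theorem~\ref{Thm: Lift} then depends only on $n$.

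Since $X$ is compact of covering dimension $n$, the map $\tau_X$ is homotopic to $\beta\circ\kappa$ for some $\kappa\colon X\to K$. Let $P$ be the polynomial given by Theorem~\ref{Thm: Lift}. By Proposition~\ref{Prop: Local}, the space $M_P$ is a closed $n$-manifold, the action has the stated local form, and $\tau_{M_P}\simeq\tau_X\circ\pi$ lifts to $\BO$. So $M_P$ is smoothable by Fact~\ref{Fact: Smoothing}(ii). This proves (ii).

For (i), let $M$ be a component of $M_P$, and let $G\subset\frS_d$ be its stabilizer. The map $M/G\to M_P/\frS_d=X$ is injective, and its image is open and closed. As $X$ is connected and $M$ is compact, it is a homeomorphism. The action of $G$ is effective and locally linear by Proposition~\ref{Prop: Local}(ii), and $|G|\le d!$.

If $n\le3$, take $M=X$. Finally, let $n=4$. The double cover of $S^4$ branched along an unknotted orientable surface of genus $h$ is $\#_h(S^2\times S^2)$, and its covering involution is smooth. Form $X\cong S^4\#X$ using a ball disjoint from the surface. We obtain a locally linear involution with quotient $X$ on
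\[
M=X\#X\#_h(S^2\times S^2).
\]
The Kirby--Siebenmann invariant of $X\#X$ is zero. By Fact~\ref{Fact: Four}, $M$ is smoothable for large $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: B}]
For (i), consider the composite $u\colon\BSp\to\BSO\to\BSTop$ of maps between simply connected spaces. If $V$ is a quaternionic bundle, then $V_{\bbR}\otimes\bbC\cong V\oplus V$. Hence $p_i(V_\bbR)=\pm2c_{2i}(V)$ modulo decomposable classes, and the first map is a rational equivalence. The second is one by Fact~\ref{Fact: Smoothing}(i). The homotopy fiber of $u$ is therefore a simple space with torsion homotopy groups, so it is rationally acyclic. Now repeat the proof of Theorem~\ref{Thm: A}(ii), with $K$ the $n$-skeleton of $\BSTop$. The resulting lift of $\tau_{M_P}$ to $\BO$ factors through $\BSp$, and Fact~\ref{Fact: Smoothing}(ii) gives the required smooth structure.

For (ii), suppose first that $M_P$ is stably parallelizable. By Proposition~\ref{Prop: Local}(iii), the rational Pontryagin classes of $X$ pull back to zero. By Proposition~\ref{Prop: Local}(iv) and Poincar\'e duality, $\pi^*$ is injective on rational cohomology. So these classes vanish.

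Conversely, suppose that they vanish. Let $B$ be the homotopy fiber of the rationalization $\BSTop\to\BSTop_\bbQ$. The Pontryagin classes identify the target with $\prod_{i\ge1}K(\bbQ,4i)$ up to weak equivalence, so $\tau_X$ lifts to a map $X\to B$. By compactness, this map factors up to homotopy through a finite complex. The space $B$ has torsion homotopy groups, and it is simply connected because $\pi_2(\BSTop_\bbQ)=0$. Thus the homotopy fiber $\Omega B$ of the inclusion of a point into $B$ is connected, and it is rationally acyclic by Fact~\ref{Fact: Serre}. Theorem~\ref{Thm: Lift} gives a transverse $P$ for which $M_P\to B$, and hence $\tau_{M_P}$, is null-homotopic. Apply Fact~\ref{Fact: Smoothing}(ii) to the constant lift.
\end{proof}

The same theorem applies to other torsion problems.

\begin{cor}\label{Cor: Torsion}
Let $X$ be a closed manifold and $k\ge2$. Each of the following can be achieved by pulling back to the splitting space of a transverse Weierstrass polynomial.
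\begin{enumerate}[(i)]
\item A given class in $H^k(X;A)$, with $A$ a torsion abelian group, becomes zero.
\item A given class in $H^k(X;\bbQ)$ becomes integral.
\item A given bundle of complex $r\times r$ matrix algebras becomes the endomorphism bundle of a vector bundle.
\end{enumerate}
\end{cor}

\begin{proof}
The classifying map factors through a finite complex. Apply Theorem~\ref{Thm: Lift} to the maps
\[
\mathrm{pt}\to K(A,k),\qquad K(\bbZ,k)\to K(\bbQ,k),\qquad\mathrm{BSL}_r(\bbC)\to\mathrm{BPGL}_r(\bbC).
\]
Their homotopy fibers $K(A,k-1)$, $K(\bbQ/\bbZ,k-1)$ and $K(\bbZ/r,1)$ are rationally acyclic.
\end{proof}

\section{Examples}\label{Sec: Examples}

We close with one case in which the cover can be written down, and two that show the limits of the construction.

\subsection{The Kervaire manifold}
Kervaire's $10$-manifold $X$ is obtained by coning off the boundary of a smooth manifold $W$, where $\Sigma=\partial W$ is an exotic $9$-sphere of order two \cite{Ker}, \cite{KM}. Choose a chart $\bbR^{10}\subset X$ and a function $f\colon X\to\bbC$ as follows. Near the closed unit ball, $f=|x|^2-1+ix_{10}$. Outside the unit ball, $f$ has positive real part. Finally, $f$ is smooth in the chart and equals $1$ outside a larger ball. Then $P=w^2-f$ is transverse, and $M_P$ is the double cover branched along an unknotted $8$-sphere. Thus $M_P\cong X\#X$. This manifold is smoothable because $\Sigma\#\Sigma$ is the standard sphere. In this example the whole obstruction lies on the top cell, and it is removed by taking two copies.

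\subsection{The degree grows with the dimension}\label{Subsec: Degree}
Let $k\ge2$ be such that $2k-1$ is prime. Let $X$ be Milnor's manifold of dimension $n=4k$, obtained by coning off the boundary of the $E_8$ plumbing. It has signature $8$, and its rational Pontryagin classes $p_i$ vanish for $i<k$. The signature theorem \cite[\S19]{MS} gives
\[
p_k[X]=\frac{8}{s_k},\qquad s_k=\frac{2^{2k}(2^{2k-1}-1)\,|B_{2k}|}{(2k)!},
\]
where $B_{2k}$ is the Bernoulli number.

Suppose that $P$ is transverse of degree $d$ and that $M_P$ is smoothable. By Proposition~\ref{Prop: Local}, the Pontryagin number $p_k[M_P]$ equals $8\,d!/s_k$, so this is an integer. Let $\ell$ be a prime factor of $2^{2k-1}-1$. The order of $2$ modulo $\ell$ is the odd prime $2k-1$, so $\ell\ge2(2k-1)+1=4k-1$. The primes dividing $(2k)!$ or the denominator of $B_{2k}$ are at most $2k+1$, which is less than $\ell$. Hence $\ell$ divides the numerator of $s_k$, and so it divides $d!$. We conclude that $d\ge n-1$.

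\subsection{The hypothesis on the fiber}
Theorem~\ref{Thm: C} fails for the Hopf fibration $S^3\to S^2$. Indeed, suppose that it had a section over some $Z_P$. The proof of Theorem~\ref{Thm: Lift} would then give a map of non-zero degree from a closed oriented surface to $S^2$ that lifts to $S^3$ up to homotopy. This is impossible, since $H^2(S^3;\bbQ)=0$.

\end{document}
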